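\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}


\begin{document}

\title{Splitting of Chern classes for bundles of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
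Let $E$ be a vector bundle of rank $r\leq n/2$ on $\P^n$ which is
invariant under a nontrivial action of $\C^*$. We prove $E$ has the
Chern classes of a split bundle, and $E$ splits if it is semistable.
The bound is optimal in ranks 2 and 3. The result follows from a
structure theorem for bundles on algebraic approximations to $B\bG$:
in the same range, every Chern character is the character of a
representation of the Lie algebra of $\bG$. In particular, the Chern
polynomial of every bundle of small rank on a product of projective
spaces factors into linear forms over $\C$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Split bundles}
All varieties and bundles will be algebraic over $\C$. A bundle is
{\em split} if it is a direct sum of line bundles.

Lee and Pandharipande \cite{LP} proved that the cobordism group
$\omega_{n,r}(\C)$ of rank $r$ bundles on $n$-folds is torsion free,
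is detected by Chern numbers, and is spanned over $\Q$ by split
bundles on products of projective spaces. So every bundle becomes
split once we may change the variety and form linear combinations.

For a single bundle on a fixed variety, splitting is much less
understood. Hartshorne \cite{Ha} conjectured that rank 2 bundles on
$\P^n$ split for $n\geq 7$. The same question arises in every rank $r$
for $n$ large compared to $r$. Even its numerical part is open: must
a bundle of small rank have the Chern classes of a split bundle?

\subsection{Projective space}
Let $h\in H^2(\P^n,\Z)$ be the hyperplane class.

\begin{Def}
A bundle $E$ on $\P^n$ is {\em $\C^*$-invariant} if there is a
nontrivial algebraic homomorphism
$\gamma:\C^*\to \mathbf{PGL}_{n+1}$ with
$\gamma(t)^*E\cong E$ for all $t$.
\end{Def}

No condition is placed on the weights of $\gamma$. Our first result
answers the numerical question for these bundles, and proves the
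semistable case of the splitting conjecture for them, in all ranks.

\begin{thm}\label{one}
Let $E$ be a $\C^*$-invariant bundle of rank $r$ on $\P^n$ with
$n\geq 2r$.
\begin{enumerate}
\item[(i)] There are integers $a_1,\ldots,a_r$ with
$c(E)=\prod_{i=1}^r(1+a_ih)$.
\item[(ii)] If $E$ is slope semistable, then
$E\cong \sO(a)^{\oplus r}$ for some $a\in\Z$.
\end{enumerate}
\end{thm}

By (i) and \cite[Theorems 2 and 4]{LP}, the bundle $E$ is cobordant
to a single split bundle on the same variety,
$$[\P^n,E]=[\P^n,\sO(a_1)\oplus\cdots\oplus\sO(a_r)]
\in\omega_{n,r}(\C)\ .$$
By (ii), the symmetry group of a stable bundle of rank
$2\leq r\leq n/2$ contains no torus of positive dimension.

\subsection{Products of projective spaces}
When the Picard rank is greater than 1, we obtain strong restrictions
without any symmetry.

\begin{thm}\label{two}
Let $X=\P^{n_1}\times\cdots\times\P^{n_k}$ with all $n_j\geq 2r$.
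For every bundle $E$ of rank $r$ on $X$,
$$c(E)=\prod_{i=1}^r(1+\xi_i)\ ,\qquad \xi_i\in H^2(X,\C)\ .$$
The same holds on every nonsingular projective toric variety whose
primitive collections all have more than $2r$ elements.
\end{thm}

For example, if $E$ has rank 2 on $\P^4\times\P^4$ and
$$c_1(E)^2-4c_2(E)=a\,h_1^2+b\,h_1h_2+c\,h_2^2\ ,$$
then $b^2=4ac$. Since $H^2(X,\Z)$ is Zariski dense in $H^2(X,\C)$,
Theorem \ref{two} determines {\em all} polynomial equations satisfied
by the Chern classes of rank $r$ bundles on $X$. They are exactly the
equations satisfied by split bundles. These equations have no
topological explanation: up to a multiple, arbitrary classes
$c_1,\ldots,c_r$ occur for topological bundles \cite{BV}.

\subsection{Characters}
Theorems \ref{one} and \ref{two} are consequences of a result about
classifying spaces. Let $\bG$ be a connected reductive group with Lie
algebra $\fg$. Let $V$ be a representation of $\bG$, and let
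$$V^\circ\subset V$$
be a $\bG$-invariant Zariski open set. When the action on $V^\circ$
is free, the quotients $V^\circ/\bG$ are Totaro's approximations
\cite{To} to $B\bG$. We do not require the action to be free.

We identify $H^*(B\bG,\C)$ with the ring $\C[\fg]^{\bG}$ of invariant
polynomials, so that a representation $W$ has Chern character
$\tr_W(e^x)$. Each invariant polynomial then defines a class in
$H^*_{\bG}(V^\circ,\C)$.

\begin{thm}\label{three}
Let $E$ be a $\bG$-equivariant bundle of rank $r$ on $V^\circ$. If
$V\setminus V^\circ$ has codimension greater than $2r$, there is a
semisimple representation
$$\pi:\fg\to\mathfrak{gl}_r$$
for which
$$c^{\bG}(E)=\det\big(1+\pi(x)\big)\in H^*_{\bG}(V^\circ,\C)\ .$$
\end{thm}

If $\bG$ is semisimple and simply connected, every $\pi$ integrates
to $\bG$ and defines a bundle. Theorem \ref{three} is then a complete
classification of the Chern classes of rank $r$ bundles, and the list
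is finite. In general, the center of $\fg$ is allowed to act in $\pi$
with complex weights.

Theorem \ref{three} is proven for tori in Section \ref{tori}, together
with Theorems \ref{one} and \ref{two}. The general case is proven in
Section \ref{red}.

\subsection{Principal bundles}
A version of Theorem \ref{three} holds for other structure groups.
Let $\bH$ be a connected reductive group with Lie algebra $\fh$.

\begin{thm}\label{four}
There is an integer $N$, depending only upon $\bG$ and $\bH$, with the
following property. Let $P$ be a $\bG$-equivariant principal
$\bH$-bundle on $V^\circ$, where $V\setminus V^\circ$ has codimension
greater than $N$. Then there is a homomorphism of Lie algebras
$\phi:\fg\to\fh$ for which
$$f(P)=f\circ\phi\in H^*_{\bG}(V^\circ,\C)$$
for all characteristic classes $f\in\C[\fh]^{\bH}$.
\end{thm}

In topology, by contrast, many maps $B\bG\to B\bH$ induce maps on
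cohomology which come from no homomorphism \cite{AM}.
Theorem \ref{four} is proven in Section \ref{prin}.

\subsection{The bound}
The null correlation bundle on $\P^3$ has rank 2 and Chern polynomial
$1+h^2$, and is invariant under $\mathbf{Sp}_4$. The Horrocks bundle on
$\P^5$ has rank 3 and Chern polynomial $1+3h^2$, and is invariant under
$\mathbf{SL}_3$. Both are stable \cite{AO,Ho,OSS}. Hence the bound
$2r$ in Theorems \ref{one} and \ref{three} cannot be lowered for $r=2$
or $r=3$. The Horrocks--Mumford bundle \cite{HM} on $\P^4$, with finite
symmetry group, shows the invariance in Theorem \ref{one} cannot be
omitted when $n=2r$.

\subsection{Earlier work}
Kaneyama \cite{Kan} and Klyachko \cite{Kl} proved splitting for
bundles of rank less than $n$ which are equivariant for the full
$n$-dimensional torus of $\P^n$. Ilten and S\"u\ss{} \cite{IS} treated
smaller tori, with the rank bounded in terms of the dimension of the
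torus. For rank 2 and a particular action of $\C^*$, see also
Stapleton \cite{St}. These results do not assume semistability. In
Theorem \ref{one}, a single arbitrary $\C^*$ suffices for all ranks up
to $n/2$.

The closest predecessor of Theorem \ref{three} is due to Ramadoss
\cite{Ram}. He used Kapranov's big Chern classes \cite{Kap}, which are
traces of unsymmetrized powers of the Atiyah class, to show that
higher Adams operations of universal bundles on Grassmannians are not
classes of bundles. The idea of obtaining algebraic obstructions from
such traces is his. The complex of Section \ref{ident} is a version,
for several vector fields at once, of the complex used by Bott
\cite{Bo} and by Carrell and Lieberman \cite{CL}.

A trace which satisfies {\em all} the identities of $r\times r$
matrices is a character, by the theory of pseudocharacters
\cite{Pr,Ta}. Geometry supplies only the identities of bounded length.
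The main work in Sections \ref{tori} and \ref{red} is to show that
length $2r$ is enough.

\subsection{Open cases}
We do not prove Hartshorne's conjecture. The integrality in
Theorem \ref{one} comes from the fixed points of $\C^*$, and the
argument says nothing about a bundle on $\P^n$ without such a symmetry.
For unstable $\C^*$-invariant bundles, we prove only the numerical
statement (i). We also do not know whether the bound $2r$ is optimal
for $r\geq 4$.

\section{Trace identities}\label{ident}

\subsection{The virtual character}
Let $n\geq 1$, and assume
$$\operatorname{codim}(V\setminus V^\circ)>n\ .$$
Let $E$ be a $\bG$-equivariant bundle of rank $r$ on $V^\circ$.
By the homotopy invariance, localization, and resolution theorems of
equivariant $K$-theory \cite{Th}, the representation ring of $\bG$
surjects onto the Grothendieck group $K^{\bG}(V^\circ)$ of equivariant
bundles. We fix representations $W^+$ and $W^-$ with
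\begin{equation}\label{kclass}
[E]=[W^+\otimes\sO]-[W^-\otimes\sO]\in K^{\bG}(V^\circ)\ .
\end{equation}

Let $\sU$ be the enveloping algebra of $\fg$, and let $\sU_k$ be the
span of the products of at most $k$ elements of $\fg$. Define
$$\tau:\sU\to\C\ ,\qquad \tau(u)=\tr_{W^+}(u)-\tr_{W^-}(u)\ .$$
Then $\tau(1)=r$, and the invariant polynomial $x\mapsto\tau(x^k)$
represents the class $k!\,\ch_k^{\bG}(E)$.

\begin{Def}
A {\em trace polynomial} is a complex polynomial in the symbols
$\tr(w)$, where $w$ runs over nonempty words in letters
$X_1,\ldots,X_m$. Its {\em length} is the largest number of letters,
counted with repetition, in any of its monomials.
\end{Def}

Given $x_1,\ldots,x_m\in\fg$, we evaluate a trace polynomial by the
substitution
$$\tr(X_{i_1}\cdots X_{i_k})\mapsto\tau(x_{i_1}\cdots x_{i_k})\ .$$

\begin{prop}\label{key}
A trace polynomial of length at most $n$ which vanishes on all
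$m$-tuples of $r\times r$ matrices also vanishes on all
$x_1,\ldots,x_m\in\fg$.
\end{prop}

We fix $x_1,\ldots,x_m$ until the end of the proof in
Section \ref{pfkey}.

\subsection{A Koszul algebra}
Let $z_a$ be linear coordinates on $V$. An element $x\in\fg$ acts on
functions by a holomorphic vector field $\zeta_x$. The functions
$\zeta_x(z_a)$ are linear.

Let $A^{0,*}(V^\circ)$ be the algebra of smooth forms of type $(0,*)$.
Adjoin odd variables $\epsilon_{ia}$ of degree $-1$, one for each
element $x_i$ and each coordinate $z_a$,
$$\sK=A^{0,*}(V^\circ)\otimes\Lambda[\epsilon_{ia}]\ .$$
The algebra $\sK$ is graded commutative. Let $D$ be the derivation of
degree 1 which equals $\bar\partial$ on forms and satisfies
$$D\epsilon_{ia}=\zeta_{x_i}(z_a)\ .$$
The right side is holomorphic, so $D^2=0$.
Let $\sK_j\subset\sK$ be the subcomplex of elements of order at most
$j$ in the variables $\epsilon$. We have
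$\sK_i\cdot\sK_j\subset\sK_{i+j}$.

\begin{lem}\label{const}
No nonzero constant lies in $D\sK_n$.
\end{lem}

\begin{proof}
By Scheja's theorem \cite{Sch}, removing an analytic set of
codimension at least $q+2$ from a complex manifold does not change
$H^q(\sO)$. Hence, holomorphic functions on $V^\circ$ extend to $V$, and
the Dolbeault groups $H^{0,q}(V^\circ)$ vanish for $1\leq q\leq n-1$.

Suppose a constant $c$ equals $D\beta$ with $\beta\in\sK_n$. We may
take $\beta$ of degree $-1$,
$$\beta=\beta_1+\cdots+\beta_j\ ,\qquad j\leq n\ ,$$
where $\beta_i$ is homogeneous of order $i$ in $\epsilon$ with
coefficients of type $(0,i-1)$. The terms of order $j$ in $D\beta=c$
give $\bar\partial\beta_j=0$. If $j\geq2$, then
$\beta_j=\bar\partial\gamma$ with $\gamma$ of order $j$. Replacing
$\beta$ by $\beta-D\gamma$ lowers $j$.

We may therefore assume $j=1$. Then
$$c=\sum_{i,a} b_{ia}\,\zeta_{x_i}(z_a)$$
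for holomorphic functions $b_{ia}$ on $V^\circ$. After extending the
$b_{ia}$ to $V$ and evaluating at the origin, we find $c=0$.
\end{proof}

\subsection{Atiyah matrices}
An element $x\in\fg$ acts on the sections of $E$ by a first order
operator. In a local holomorphic frame, the operator is
$\zeta_x+\ell_x$ for a holomorphic matrix $\ell_x$.

Choose a smooth connection on $E$ with $(0,1)$-part $\bar\partial$. In
the frame, write the covariant derivative along
$\partial/\partial z_a$ as $\partial/\partial z_a+\Gamma_a$. Define
\begin{equation}\label{atiyah}
\begin{split}
F_i&=\ell_{x_i}-D\Big(\sum_a\epsilon_{ia}\Gamma_a\Big)\\
&=\Big(\ell_{x_i}-\sum_a\zeta_{x_i}(z_a)\Gamma_a\Big)
+\sum_a\epsilon_{ia}\,\bar\partial\Gamma_a\ .
\end{split}
\end{equation}
The first term of the second line is the difference between the action
of $x_i$ and the covariant derivative along $\zeta_{x_i}$. The forms
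$\bar\partial\Gamma_a$ are components of the curvature. Both are
tensors. Hence, $F_i$ is a global endomorphism of $E$ with coefficients
in $\sK$. It has degree 0 and order at most 1 in $\epsilon$. By the
first line of \eqref{atiyah}, $DF_i=0$.

\begin{lem}\label{words}
For every word of length $k$,
$$\tr(F_{i_1}\cdots F_{i_k})-\tau(x_{i_1}\cdots x_{i_k})\in D\sK_k\ .$$
\end{lem}

\begin{proof}
A change of connection replaces $\Gamma_a$ by $\Gamma_a+B_a$ for
global smooth endomorphisms $B_a$ of $E$. Then $F_i$ changes by
$-D(\sum_a\epsilon_{ia}B_a)$. Changing one factor at a time, we see
the class of
$$\tr(F_{i_1}\cdots F_{i_k})\in\sK_k/D\sK_k$$
is independent of the connection.

Let $0\to E'\to E\to E''\to0$ be an exact sequence of equivariant
bundles. By a partition of unity, there is a connection on $E$ as
above which preserves $E'$. In an adapted frame, the $F_i$ are block
triangular, and the diagonal blocks are the corresponding matrices for
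$E'$ and $E''$. So the class is additive and defines a homomorphism
$$K^{\bG}(V^\circ)\to\sK_k/D\sK_k\ .$$
For $W\otimes\sO$ with the trivial connection, $F_i$ is the constant
matrix by which $x_i$ acts on $W$. The Lemma follows from
\eqref{kclass}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}\label{pfkey}
Let $\Phi$ be the trace polynomial. Since $\Phi$ vanishes on complex
matrices, it vanishes on $r\times r$ matrices over every commutative
$\C$-algebra. Locally, the $F_i$ are $r\times r$ matrices whose entries
have degree 0 and therefore commute. Hence
$$\Phi(F_1,\ldots,F_m)=0\in\sK\ .$$
The traces of words in the $F_i$ are $D$-closed. By Lemma \ref{words}
and the bound on the length, $\Phi(F_1,\ldots,F_m)$ differs from the
constant $\Phi(x_1,\ldots,x_m)$ by an element of $D\sK_n$. The constant
vanishes by Lemma \ref{const}. \qed

\subsection{Cayley--Hamilton}
Assume $n\geq r$. For $x\in\fg$, let $\chi_x(t)$ be the monic
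polynomial of degree $r$ whose roots have first $r$ power sums
$\tau(x),\ldots,\tau(x^r)$. Its coefficients are invariant polynomials
in $x$. Up to sign, they represent the equivariant Chern classes
of $E$.

By Newton's formulas, the coefficients of the characteristic
polynomial $\chi_X$ of a matrix $X$ are trace polynomials. We may
therefore apply Proposition \ref{key} to the Cayley--Hamilton identity
$\tr(\chi_X(X)\,w)=0$ for words $w$ of length at most $n-r$. We obtain
\begin{equation}\label{CH}
\tau\big(\chi_x(x)\,u\big)=0\qquad
\text{for all } x\in\fg,\ u\in\sU_{n-r}\ .
\end{equation}
Let $p_k(x)$ be the $k^{\rm th}$ power sum of the roots of $\chi_x$.
The case $u=x^j$ of \eqref{CH} is the recursion satisfied by power
sums, so
\begin{equation}\label{newton}
\tau(x^k)=p_k(x)\qquad\text{for } 0\leq k\leq n\ .
\end{equation}

\section{Tori}\label{tori}

\subsection{Factorization}
In Sections \ref{tori} and \ref{red}, we assume $n\geq 2r$. Let
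$\ft\subset\fg$ be the Lie algebra of a maximal torus.

\begin{prop}\label{factor}
There are linear forms $\mu_1,\ldots,\mu_r\in\ft^*$ with
$$\chi_x(t)=\prod_{i=1}^r\big(t-\mu_i(x)\big)
\qquad\text{for all } x\in\ft\ .$$
\end{prop}

\begin{proof}
On a small ball about a general point of $\ft$, we can write
$$\chi_x(t)=\prod_{i=1}^d\big(t-\lambda_i(x)\big)^{m_i}$$
for holomorphic functions $\lambda_i$ with distinct values.
We will show the $\lambda_i$ are linear.

Fix $x$ in the ball and $y\in\ft$. Let $Q$ be a polynomial in one
variable of degree at most $2r$. By \eqref{newton}, for small $s$,
$$\tau\big(Q(x+sy)\big)=\sum_i m_i\,Q\big(\lambda_i(x+sy)\big)\ .$$
The elements $x$ and $y$ commute. Differentiating twice at $s=0$ yields
\begin{equation}\label{hess}
\tau\big(Q''(x)\,y^2\big)=
\sum_i m_i\Big(Q''(\lambda_i)\,(\partial_y\lambda_i)^2
+Q'(\lambda_i)\,\partial_y^2\lambda_i\Big)\ ,
\end{equation}
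where the right side is evaluated at $x$.

Fix an index $j$. We choose $Q$ to satisfy
$$Q'(t)\equiv\delta_{ij}\mod\big(t-\lambda_i(x)\big)^{m_i+1}
\qquad\text{for } 1\leq i\leq d\ .$$
The product of the moduli has degree $r+d\leq2r$, so there is a
solution with $\deg Q'\leq 2r-1$. Then
$$Q''=\chi_x\cdot q\ ,\qquad \deg q\leq r-2\ .$$
Since $q(x)y^2\in\sU_r$, the left side of \eqref{hess} vanishes by
\eqref{CH}. The right side equals $m_j\,\partial_y^2\lambda_j$.

Hence, each $\lambda_j$ is affine linear on the ball, and the
factorization of $\chi_x$ extends to all of $\ft$. Since
$\chi_0(t)=t^r$, the $\lambda_j$ have no constant terms.
\end{proof}

When $\bG$ is a torus, Proposition \ref{factor} is
Theorem \ref{three}.

\subsection{Proof of Theorem \ref{two}}
By Cox's construction \cite{Cox}, a nonsingular projective toric
variety is a free quotient
$$X=V^\circ/\bT$$
by a torus $\bT$. The complement of $V^\circ$ is a union of coordinate
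subspaces whose codimensions are the sizes of the primitive
collections. For a product of projective spaces, the codimensions are
the numbers $n_j+1$. A bundle on $X$ is an equivariant bundle on
$V^\circ$, and $H^*_{\bT}(V^\circ,\C)=H^*(X,\C)$. We take $\xi_i$ to be
the class of the linear form $\mu_i$ of Proposition \ref{factor}. \qed

\subsection{Proof of Theorem \ref{one}}
Let $\P^n$ be the space of lines in $V=\C^{n+1}$, and lift $\gamma$ to
a linear action on $V$.

We first make $E$ equivariant. Choose $k$ for which $E(k)$ is generated
by $M=H^0(E(k))$. The group $\C^*\times\mathbf{GL}(M)$ acts on the Quot
scheme of $M\otimes\sO(-k)$. The stabilizer of the quotient $E$ is a
linear algebraic group, and it surjects onto $\C^*$ by invariance. A
maximal torus of the stabilizer also surjects onto $\C^*$. After
replacing $\gamma$ by a positive power, we thus obtain a lift of the
action to $E$.

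Let $v_0,\ldots,v_n$ be a basis of eigenvectors of $\gamma$ with weights
$w_0,\ldots,w_n\in\Z$. The action on $\P^n$ is nontrivial, so we may
assume $w_0\neq w_1$. Let $\bT=\C^*\times\C^*$ act on $V$ by
$$(s,t)\cdot v_j=s\,t^{w_j}\,v_j\ .$$
The pull-back of $E$ to $V^\circ=V\setminus\{0\}$ is
$\bT$-equivariant. The origin has codimension $n+1$, so
Proposition \ref{factor} provides $\mu_1,\ldots,\mu_r\in\ft^*$.

The point $v_j\in V^\circ$ is fixed by the one-parameter subgroup of
$\bT$ generated by
$$x_j=(-w_j,1)\in\ft\ .$$
Restrict \eqref{kclass} to this point and this subgroup. We see
$\tau(x_j^k)$ is the trace of $x_j^k$ on the fiber of $E$ at $v_j$.
The roots $\mu_i(x_j)$ of $\chi_{x_j}$ are therefore the weights of the
fiber, which are integers. Since $x_0-x_1=(w_1-w_0,0)$, the numbers
$$a_i=\mu_i(1,0)$$
are rational. Restricting to the first factor of $\bT$ gives
$$c(E)=\prod_{i=1}^r(1+a_ih)\ .$$
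As $r\leq n$, the elementary symmetric functions of the $a_i$ are
integers. Hence $a_i\in\Z$, which proves (i).

Now let $E$ be slope semistable. Bogomolov's inequality
\cite[Theorem 7.3.1]{HL} gives
$$0\leq\int_{\P^n}\big(2r\,c_2(E)-(r-1)\,c_1(E)^2\big)h^{n-2}
=-\sum_{i<j}(a_i-a_j)^2\ .$$
So all the $a_i$ equal one integer $a$, and $E(-a)$ is semistable with
vanishing Chern classes. Such a bundle is an iterated extension of
flat unitary bundles \cite[Theorems 1 and 2]{Si}. Since $\P^n$ is
simply connected and $H^1(\P^n,\sO)=0$, the bundle $E(-a)$ is
trivial. \qed

\section{Reductive groups}\label{red}

\subsection{Weights}
Let $\Pi\subset\ft^*$ be the set of the linear forms $\mu_i$ of
Proposition \ref{factor}. For $\nu\in\ft^*$, let $w(\nu)$ be the number
of indices with $\mu_i=\nu$. Since $\chi_x$ is invariant, the function
$w$ is invariant under the Weyl group. We must show $w$ is the weight
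multiplicity function of a representation.

By the Poincar\'e--Birkhoff--Witt theorem, symmetrization
$\Sym(\fg)\to\sU$ is an isomorphism of $\fg$-modules. So there is a
unique linear functional $\widetilde\tau$ on $\sU$ with
$$\widetilde\tau(x^k)=p_k(x)\qquad\text{for all } x\in\fg,\ k\geq0\ .$$
The $p_k$ are invariant, so
$\widetilde\tau(uu')=\widetilde\tau(u'u)$. By \eqref{newton},
$\widetilde\tau$ agrees with $\tau$ on $\sU_n$. Hence,
Proposition \ref{key} and equation \eqref{CH} also hold for
$\widetilde\tau$. Viewing $p\in\Sym(\ft)\subset\sU$ as a polynomial
function on $\ft^*$, we have
\begin{equation}\label{meas}
\widetilde\tau(p)=\sum_{\nu}w(\nu)\,p(\nu)\ .
\end{equation}

\subsection{Strings}
Let $\alpha$ be a root with coroot $\alpha^\vee\in\ft$. An
{\em $\alpha$-string} is a maximal subset of $\Pi$ of the form
$$S=\{\lambda,\ \lambda-\alpha,\ \ldots,\ \lambda-(l-1)\alpha\}\ .$$
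The $\alpha$-strings partition $\Pi$ and are permuted by the
reflection $s_\alpha$.

\begin{prop}\label{string}
Every $\alpha$-string is preserved by $s_\alpha$.
\end{prop}

\begin{proof}
Choose root vectors $e,f$ for $\alpha,-\alpha$ with
$[e,f]=\alpha^\vee$. For $p\in\Sym(\ft)$, define
$$\tau_k(p)=\widetilde\tau(p\,e^kf^k)\ ,\qquad
p^-(\nu)=p(\nu-\alpha)\ .$$
In $\sU$, we have $pf=fp^-$ and
$$e^kf^k=f\,e^kf^{k-1}+k\,(\alpha^\vee-k+1)\,e^{k-1}f^{k-1}\ .$$
Since $\widetilde\tau$ is a trace, we obtain the recursion
\begin{equation}\label{rec}
\tau_k(p-p^-)=k\,\tau_{k-1}\big((\alpha^\vee-k+1)\,p\big)\ .
\end{equation}
The case $k=1$ is familiar from the proof of Freudenthal's formula.
The map $p\mapsto p-p^-$ is surjective, so \eqref{rec} determines
$\tau_k$ from $\tau_{k-1}$.

Suppose a string $S$, of length $l$ and with top element $\lambda$, is
not preserved. Each of the two strings $S$ and $s_\alpha S$ contains
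$l-1$ pairs of consecutive elements. Let
$$\overline w(\nu)=\max\big(w(\nu),w(\nu+\alpha)\big)\ .$$
Then
\begin{equation}\label{count}
\sum_\nu\overline w(\nu)
=2r-\sum_\nu\min\big(w(\nu),w(\nu+\alpha)\big)\leq 2r-2(l-1)\ .
\end{equation}

Choose $x\in\ft$ with $\alpha(x)=1$ which separates the points of
$\Pi\cup(\Pi-\alpha)$. Let $S'$ be any $\alpha$-string. By
\eqref{count}, there is a polynomial $g(t)$ of degree at most
$2r-2l+1$ which, modulo $(t-\nu(x))^{\overline w(\nu)}$, is congruent
to 1 for $\nu\in S'\cup(S'-\alpha)$ and to 0 for all other $\nu$.
For $\nu\in\Pi$, the constants prescribed at $\nu$ and at $\nu-\alpha$
are equal, and both congruences have order at least $w(\nu)$. Hence
$$g(t)-g(t-1)=\chi_x(t)\,q(t)\ ,\qquad \deg q\leq r-2l\ .$$
For $k\leq l$, the element $q(x)e^kf^k$ lies in $\sU_r$. By \eqref{CH}
and \eqref{rec},
\begin{equation}\label{sumzero}
\tau_{k-1}\big((\alpha^\vee-k+1)\,g(x)\big)=0
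\qquad\text{for } 1\leq k\leq l\ .
\end{equation}

We claim, for $0\leq k\leq l$,
$$\tau_k(p)=\sum_\nu w_k(\nu)\,p(\nu)$$
for a function $w_k$ which is supported on $\Pi$ and vanishes on the
lowest $k$ elements of each $\alpha$-string (on the whole string, if
it has fewer than $k$ elements). For $k=0$, we take $w_0=w$ by
\eqref{meas}. Given $w_{k-1}$, let
$$b(\nu)=k\,\big(\nu(\alpha^\vee)-k+1\big)\,w_{k-1}(\nu)\ ,\qquad
w_k(\nu)=\sum_{j\geq0}b(\nu+j\alpha)\ .$$
By \eqref{sumzero}, the sum of $b$ over each string $S'$ is 0. So $w_k$
has the required support. Since
$$w_k(\nu)-w_k(\nu+\alpha)=b(\nu)\ ,$$
the functional defined by $w_k$ satisfies \eqref{rec} and therefore
equals $\tau_k$. The claim is proven.

At the top element $\lambda$ of $S$, each step gives
$w_k(\lambda)=b(\lambda)$. Therefore
$$0=w_l(\lambda)=l!\;w(\lambda)\prod_{j=0}^{l-1}
\big(\lambda(\alpha^\vee)-j\big)\ .$$
So $\lambda(\alpha^\vee)\in\{0,\ldots,l-1\}$, and
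$s_\alpha\lambda=\lambda-\lambda(\alpha^\vee)\alpha$ lies in $S$. Then
$s_\alpha S=S$, a contradiction.
\end{proof}

By Proposition \ref{string}, the elements of $\Pi$ take integer values
on all coroots, and $\Pi$ is saturated in the sense of
\cite[Section 13.4]{Hu}. Fix positive roots, and order weights by
dominance. For dominant $\lambda$, let $L_\lambda$ be the irreducible
representation of $\fg$ of highest weight $\lambda$, with weight spaces
$L_\lambda(\nu)$. Since $w$ is Weyl invariant,
$$w(\nu)=\sum_\lambda m_\lambda\dim L_\lambda(\nu)$$
for unique integers $m_\lambda$, almost all 0. We call $\lambda$ a
{\em constituent} if $m_\lambda\neq0$. Invariant polynomials are
determined by their restrictions to $\ft$, so
\begin{equation}\label{virt}
\widetilde\tau=\sum_\lambda m_\lambda\,\tr_{L_\lambda}\ .
\end{equation}

\begin{lem}\label{inside}
If $\lambda$ is a constituent, all weights of $L_\lambda$ lie in $\Pi$.
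\end{lem}

\begin{proof}
Let $\lambda'\geq\lambda$ be a maximal constituent. Then
$w(\lambda')=m_{\lambda'}\neq0$, so $\lambda'\in\Pi$. The weights of
$L_{\lambda'}$ form the smallest saturated set containing $\lambda'$,
and they include the weights of $L_\lambda$, see
\cite[Sections 13.4 and 21.3]{Hu}.
\end{proof}

\subsection{Positivity}

\begin{prop}\label{pos}
All the integers $m_\lambda$ are nonnegative.
\end{prop}

\begin{proof}
Let $C\in\sU_2$ be the Casimir element of $[\fg,\fg]$. It acts on
$L_\lambda$ by a scalar $c_\lambda$. For dominant weights
$\lambda'>\lambda$, we have $c_{\lambda'}>c_\lambda$. To each
$\nu\in\Pi$, we associate a signed measure on $\C$ and a power series,
$$\sigma_\nu=\sum_\lambda m_\lambda\dim L_\lambda(\nu)\,
\delta_{c_\lambda}\ ,$$
$$f_\nu(z)=\prod_\lambda(1-c_\lambda z)^{m_\lambda\dim L_\lambda(\nu)}
=\sum_{i\geq0}f_{\nu,i}\,z^i\ .$$
The measure $\sigma_\nu$ has total mass $w(\nu)$. For $k\geq1$, its
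$k^{\rm th}$ moment is the coefficient of $-z^k/k$ in $\log f_\nu$.
Write the truncation of $f_\nu$ to degree $w(\nu)$ as
$\prod_{i=1}^{w(\nu)}(1-b_iz)$, with $b_i=0$ allowed, and let
$$\sigma'_\nu=\sum_i\delta_{b_i}\ .$$

Suppose $f_{\nu,i}=0$ for all $\nu\in\Pi$ and all $i>w(\nu)$. Then
$\sigma_\nu$ and $\sigma'_\nu$ have the same moments, so
$\sigma_\nu=\sigma'_\nu$ is a positive measure. For a constituent
$\lambda$, the mass of $\sigma_\lambda$ at $c_\lambda$ is $m_\lambda$,
and the Proposition follows.

Otherwise, let $j$ be the least integer for which the set
$$\Pi_0=\{\,\nu\in\Pi\ |\ j>w(\nu),\ f_{\nu,j}\neq0\,\}$$
is nonempty. We will find an identity of length at most $2r$ which
$\widetilde\tau$ violates.

The set $\Pi_0$ is Weyl invariant. Let $\mu$ be a maximal element of
$\Pi_0$, which is then dominant. Let $s$ be the number of constituents
strictly greater than $\mu$, and let
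$$o=j-w(\mu)\geq1\ .$$
The measure $\sigma_\mu-\sigma'_\mu$ is nonzero and has at most
$s+1+w(\mu)$ atoms. Its moments of orders $0,\ldots,j-1$ vanish. By
Vandermonde's determinant, $j\leq s+w(\mu)$, so $o\leq s$.

Each of the $s$ constituents greater than $\mu$ has a Weyl orbit with
at least two elements. These orbits are disjoint. They lie in $\Pi$ by
Lemma \ref{inside}, and they avoid $\Pi_0$ by the maximality of $\mu$.
Since $\sum_\nu w(\nu)=r$, we conclude
\begin{equation}\label{room}
w(\mu)+\big(|\Pi_0|-1\big)+2o\leq r\ .
\end{equation}

For $r\times r$ matrices $M$ and $Z$, the Laurent series
\begin{equation}\label{adj}
t^r\exp\Big(-\sum_{i\geq1}\frac{\tr(M^i)}{i\,t^i}\Big)\cdot
\sum_{i\geq0}\frac{\tr(ZM^i)}{t^{i+1}}
\end{equation}
equals $\det(t-M)\tr\big(Z(t-M)^{-1}\big)$, which is a polynomial in
$t$. For $k\geq1$, the coefficient of $t^{-k}$ in \eqref{adj} is
therefore a trace identity. It is linear in $Z$ and homogeneous of
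degree $r+k-1$ in $M$.

Choose $x\in\ft$ separating the points of $\Pi$, and let
$$g(t)=\prod_{\nu\in\Pi_0\setminus\{\mu\}}\big(t-\nu(x)\big)\ .$$
Substitute
$$M=x+\varepsilon C\ ,\qquad Z=g(x)\,C$$
in \eqref{adj}, and evaluate the traces by $\widetilde\tau$. Let $R(t)$
be the coefficient of $\varepsilon^{j-1}$ in the result. Each
occurrence of $C$ contributes two letters. For $1\leq k\leq o$, the
coefficient of $t^{-k}$ in $R$ thus comes from an identity of length at
most
$$(r+k-1)+(j-1)+(|\Pi_0|-1)+2\ \leq\ r+w(\mu)+2o+|\Pi_0|-1\ .$$
By \eqref{room}, the length is at most $2r$. By Proposition \ref{key},
\begin{equation}\label{vanish}
\text{the coefficients of } t^{-1},\ldots,t^{-o}
\text{ in } R \text{ vanish.}
\end{equation}

We now compute $R$ from \eqref{virt} and Lemma \ref{inside}. Let
$$\Delta_\nu=\big(t-\nu(x)\big)^{w(\nu)}
f_\nu\Big(\frac{\varepsilon}{t-\nu(x)}\Big)
=\sum_{i\geq0}f_{\nu,i}\,\varepsilon^i\,
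\big(t-\nu(x)\big)^{w(\nu)-i}\ .$$
The first factor of \eqref{adj} becomes $\prod_{\nu\in\Pi}\Delta_\nu$,
and the second becomes
$-\sum_{\nu\in\Pi} g(\nu(x))\,\partial_\varepsilon\log\Delta_\nu$.
Their product is
$$-\sum_{\nu\in\Pi}g\big(\nu(x)\big)\;\partial_\varepsilon\Delta_\nu
\prod_{\nu'\neq\nu}\Delta_{\nu'}\ .$$
By the choice of $j$, the coefficient of $\varepsilon^i$ in
$\Delta_\nu$ is a polynomial in $t$ when $i<j$. The same is true for
$i=j$ unless $\nu\in\Pi_0$. By the choice of $g$,
$$R(t)=-j\,f_{\mu,j}\;g\big(\mu(x)\big)\,
\frac{\chi_x(t)}{(t-\mu(x))^{j}}\ +\ \text{polynomial}\ .$$
So $R$ has a single finite pole, of order exactly $o$. Its polar part
is $q(t)/(t-\mu(x))^o$ with $q\neq0$ and $\deg q<o$. The expansion of
the polar part at infinity starts with a nonzero multiple of
$t^{\deg q-o}$, contradicting \eqref{vanish}.
\end{proof}

\subsection{Proof of Theorem \ref{three}}
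By Proposition \ref{pos},
$$\pi=\bigoplus_\lambda L_\lambda^{\oplus m_\lambda}$$
is a semisimple representation of $\fg$ of dimension $r$. By
\eqref{virt},
\begin{equation}\label{agree}
\tau(u)=\tr\pi(u)\qquad\text{for all } u\in\sU_n\ .
\end{equation}
In particular, $\chi_x$ is the characteristic polynomial of $\pi(x)$.
Hence $\det(1+\pi(x))$ represents $c^{\bG}(E)$. \qed

\section{Principal bundles}\label{prin}

\subsection{Invariants of tuples}
We will use three results from invariant theory.
\begin{enumerate}
\item[(i)] The conjugation invariants of tuples of $r\times r$
matrices are generated by the traces of words of length at most $r^2$.
Two semisimple tuples with the same invariants are conjugate
\cite{Pr,Raz}.
\item[(ii)] If a tuple in $\fh^m$ has closed $\bH$-orbit, the
algebraic Lie algebra which it generates is the Lie algebra of a
reductive subgroup \cite{Ri}. The tuple then acts semisimply in every
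representation of $\bH$.
\item[(iii)] If homogeneous invariants of a representation of $\bH$
cut out the null cone, the ring of invariants is finite over the
subring which they generate (Hilbert).
\end{enumerate}

By Chevalley's theorem, $\C[\fh]^{\bH}$ is spanned by the functions
$\tr(\rho(y)^k)$ for representations $\rho$ of $\bH$. Choose
representations $\rho_1,\ldots,\rho_p$, with $\rho_1$ faithful, and an
integer $d\geq(\dim\rho_1)^2$ such that the functions
$$\tr\big(\rho_a(y)^k\big)\ ,\qquad 1\leq a\leq p,\ \ 1\leq k\leq d$$
generate $\C[\fh]^{\bH}$. Let $m=\dim\fg$, and let
$$B\subset\C[\fh^m]^{\bH}$$
be the graded subring generated by the functions
\begin{equation}\label{gens}
\tr\big(\rho_a(y_{i_1})\cdots\rho_a(y_{i_k})\big)\ ,
\qquad 1\leq k\leq d\ .
\end{equation}

\begin{lem}\label{lift}
Every algebra homomorphism $B\to\C$ is evaluation at a tuple in
$\fh^m$ with closed orbit.
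\end{lem}

\begin{proof}
Suppose the functions \eqref{gens} vanish at $(y_1,\ldots,y_m)$. By
(i), all nonempty words in the $\rho_1(y_i)$ have trace 0. So the Lie
algebra generated by the $y_i$ consists of nilpotent elements. It lies
in the nilradical of a Borel subalgebra, and the tuple lies in the null
cone. By (iii), $\C[\fh^m]^{\bH}$ is finite over $B$. A homomorphism
$B\to\C$ therefore extends to $\C[\fh^m]^{\bH}$, where it corresponds
to a closed orbit.
\end{proof}

\subsection{Proof of Theorem \ref{four}}
Choose $N\geq\max(d,\,2\dim\rho_1)$ such that the ideal of relations
among the generators \eqref{gens} is generated by homogeneous relations
of degree at most $N$. We apply the previous sections with $n=N$.

Let $E_a$ be the equivariant bundle associated to $P$ and $\rho_a$, and
let $\tau^a$ be its virtual character. Let $x_1,\ldots,x_m$ be a basis
of $\fg$. We choose the connections on the $E_a$ to be induced by one
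connection on $P$. In a local holomorphic trivialization of $P$, formula
\eqref{atiyah} defines elements $F_i$ with values in $\fh$, and the
matrices attached to $E_a$ are $\rho_a(F_i)$. The coefficients of the
$F_i$ commute. Hence the traces of words in the $\rho_a(F_i)$ satisfy
every relation which holds among the functions \eqref{gens}. By
Lemmas \ref{const} and \ref{words}, exactly as in
Section \ref{pfkey}, the assignment
$$\tr\big(\rho_a(y_{i_1})\cdots\rho_a(y_{i_k})\big)\ \mapsto\
\tau^a(x_{i_1}\cdots x_{i_k})$$
respects the homogeneous relations of degree at most $N$. It therefore
defines a homomorphism $B\to\C$.

By Lemma \ref{lift}, the homomorphism is evaluation at a tuple
$(y_1,\ldots,y_m)$ with closed orbit. Define a linear map
$$\phi:\fg\to\fh\ ,\qquad\phi(x_i)=y_i\ .$$
Let $\pi$ be the representation associated to $E_1$ by
Theorem \ref{three}. By \eqref{agree}, the tuples $(\rho_1(y_i))$ and
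$(\pi(x_i))$ have the same traces on words of length at most $d$. The
first tuple is semisimple by (ii), and the second by
Theorem \ref{three}. By (i), they are conjugate. So $\rho_1\circ\phi$
is a homomorphism of Lie algebras. Since $\rho_1$ is faithful, $\phi$
is a homomorphism as well.

Finally, for $x\in\fg$ and $k\leq d$,
$$\tr\big(\rho_a(\phi(x))^k\big)=\tau^a(x^k)\ ,$$
and the right side represents $k!\,\ch^{\bG}_k(E_a)$. The equality
$f(P)=f\circ\phi$ thus holds for a set of generators $f$ of
$\C[\fh]^{\bH}$, and hence for all $f$. \qed

\end{document}
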